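\documentclass{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{question}{Question}

\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_{m}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Fbar}{\bar{F}}
\newcommand{\Nv}{\mathrm{N}v}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Res}{Res}

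\title[Primitive subgroups of abelian varieties and tori]
{Primitive subgroups of large rank in abelian varieties and tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Fix a number field $F$, an abelian variety $A/F$ of dimension $g \geq 1$,
and a subgroup $\Gamma$ of $A(F)$. At a place $v$ of good reduction, with
residue field $k_{v}$ of order $\Nv$, put
$$i_{v} = \bigl[A(k_{v}) : \red_{v}\Gamma\bigr].$$
We call $\Gamma$ \emph{primitive} at $v$ if $i_{v}=1$. For each prime $\ell$,
the condition $\ell \nmid i_{v}$ is a condition on the Frobenius at $v$ in a
Kummer extension of $F$. Imposing all of these conditions at once predicts a
density for the primitive places. The following analogue of Artin's primitive
root problem was raised for elliptic curves by Lang and Trotter \cite{LT}.

\begin{question}
Does the set of places at which $\Gamma$ is primitive have the predicted density?
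\end{question}

We answer this in every dimension for subgroups of large rank, assuming the
Riemann hypothesis for Dedekind zeta functions (GRH).

\begin{thmA}
Assume GRH. Let $A$ be simple over $F$ and let $\Gamma$ have rank greater than
$8g^{3}-2g$. Then for each $m \geq 1$ the places with $i_{v}=m$ have the
predicted density $\delta(m)$, and $\sum_{m}\delta(m)=1$. Moreover, there is an
integer $N$ such that $\delta(1)>0$ if and only if $i_{v}$ is prime to $N$ for
at least one place $v \nmid N$ of good reduction.
\end{thmA}

The full result (Theorem~\ref{t:main}) covers every product of an abelian
variety and a torus. It implies, under GRH, that every abelian variety has a
finite extension of the ground field over which its Mordell--Weil group is
primitive at a positive proportion of places. It also gives finitely generated
subgroups of a cyclic number field which generate the multiplicative group of
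the residue field at a positive proportion of the inert primes. We cannot remove
GRH, and we do not settle the case of cyclic $\Gamma$.

Artin's original problem was solved under GRH by Hooley \cite{Hooley}. Under the
same hypothesis Gupta and Murty \cite{GM} answered the question for subgroups of
large rank in elliptic curves over $\Q$; see \cite{AGM} for further results and
\cite{HV} for function fields. In higher dimension, Virdol \cite{Virdol} treated
under GRH the weaker condition that $A(k_{v})/\red_{v}\Gamma$ have fewer than
$2g$ cyclic factors. To our knowledge, for simple $A$ of dimension at least two,
no subgroup was known to be primitive at infinitely many places, even under GRH.
Tori present the same difficulty in dimension greater than one; see
\cite{Roskam} for inert primes in quadratic fields.

The obstacle is the possibility that $i_{v}$ has a very large prime factor. In
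dimension one this is excluded by a pigeonhole argument (see \cite{Matthews} and
\cite{GM}): if $\Gamma$ has rank $r$, then $\#\red_{v}\Gamma \leq X$ for only
$O(X^{1+2/r})$ places. However large $r$ is, the resulting lower bound for the
typical size of $\red_{v}\Gamma$ is less than $\Nv$, whereas $A(k_{v})$ has about
$\Nv^{g}$ elements. Our main new ingredient is the following unconditional
estimate.

\begin{thmB}
Let $A$ be simple over $F$ and let $\Gamma$ have rank $r \geq 1$. For $X \geq 1$,
$$\sum_{\#\red_{v}\Gamma \leq X} \log \Nv \ll X^{1/g+2/r}.$$
Hence, for each $\eps>0$, one has $i_{v} \leq \Nv^{2g^{2}/(r+2g)+\eps}$ outside
a set of density zero.
\end{thmB}

The term $1/g$ cannot be lowered, as every good place with
$4\Nv \leq X^{1/g}$ occurs in the sum.

Here is the argument for $F=\Q$. Embed $A$ in projective space and choose a
degree $L \asymp X^{1/g}$ for which the forms of degree $L$ on $A$ span a space
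of dimension $R \geq 2X$. A zero estimate provides $R$ points of $\Gamma$, of
height $O(X^{2/r})$, at which a basis of this space has non-zero determinant
$\Delta$. If $\#\red_{p}\Gamma \leq X$, the matrix has rank at most $R/2$ modulo
$p$, so $\Delta$ is divisible by $p$ at least $R/2$ times. Since
$\log|\Delta| \ll RLX^{2/r}$, Theorem~B follows. For large $r$ this confines the
prime factors of $i_{p}$, for almost all $p \leq x$, to a range
$\ell \leq x^{\beta}$ with $\beta$ small. In that range Kummer theory and GRH
show that the primes $\ell>y$ affect a proportion $O(1/y)$ of the $p$. The
Chebotarev theorem handles the primes $\ell \leq y$.

The determinant is an interpolation determinant in the sense of Laurent
\cite{Laurent}. Extracting divisibility from points which coincide modulo primes
is familiar from Gallagher's larger sieve \cite{Gallagher} and from the
determinant method of Heath-Brown \cite{HB} and Salberger. The division of the
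primes $\ell$ into ranges follows Hooley and Gupta--Murty.

Section~\ref{s:kummer} defines the predicted distribution of the index and
establishes its basic properties. Section~\ref{s:det} proves the general form of
Theorem~B. Neither section uses GRH, which first appears in
Section~\ref{s:middle}. The general form of Theorem~A is proved in
Section~\ref{s:main}, and the two applications above in Section~\ref{s:ex}.

\section{Kummer theory and the index} \label{s:kummer}

\subsection{Independent points}

From now on $G = A \times T$ is the product of an abelian variety and a torus
over $F$, of dimension $g \geq 1$, and $\Gamma$ is a finitely generated subgroup
of $G(F)$. We write $G$ additively and regard $\Fbar$ as a subfield of $\C$. Put
$b = 2\dim A+\dim T$, so that $G[n] \cong (\Z/n)^{b}$. Let $\kappa=1$ if $G$ is
a torus and $\kappa=2$ otherwise; thus $b \leq \kappa g$. The relevant notion of
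rank is
$$r = r(\Gamma) = \min\bigl\{\rank \varphi(\Gamma) :
0 \neq \varphi \in \End_{F}G\bigr\}.$$
If $G$ is simple over $F$, this is the rank of $\Gamma$.

A finite place $v$ is \emph{good} if $A$ and $T$ have good reduction at $v$ and
the points of $\Gamma$ are integral at $v$. All but finitely many places are
good. For such $v$ we set $Q_{v} = G(k_{v})/\red_{v}\Gamma$ and
$i_{v}=\#Q_{v}$. Densities are natural densities, with places ordered by norm.
Implied constants may depend on $F$, $G$ and $\Gamma$.

Abelian varieties and tori are completely reducible up to isogeny. Consequently
every proper algebraic $F$-subgroup of a power $G^{s}$ is killed by a non-zero
$F$-homomorphism $G^{s} \to G$. We use this in the next two lemmas.

\begin{lemma} \label{l:quot}
If $H$ is a proper algebraic subgroup of $G_{\C}$, then
$\Gamma/(\Gamma \cap H)$ has rank at least $r$.
\end{lemma}
\begin{proof}
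The Zariski closure of $\Gamma \cap H$ is a proper subgroup defined over $F$, so
it is killed by some non-zero $\varphi \in \End_{F}G$. Then $\varphi(\Gamma)$ is
a quotient of $\Gamma/(\Gamma \cap H)$.
\end{proof}

\begin{lemma} \label{l:indep}
If $r \geq sb$, there is a point $(P_{1},\ldots,P_{s}) \in \Gamma^{s}$ which
generates a Zariski dense subgroup of $G^{s}$.
\end{lemma}
\begin{proof}
Let $D$ be the semisimple algebra $\End_{F}G \otimes \Q$. It is enough to find
$s$ elements of $\Gamma \otimes \Q$ which are linearly independent over $D$ in
$G(F) \otimes \Q$. Suppose that $P_{1},\ldots,P_{j}$ have been found, with
$0 \leq j<s$, and let $U = \sum_{i \leq j} DP_{i}$. For
$P \in \Gamma \otimes \Q$ define
$$\phi_{P} : D \to \bigl(G(F) \otimes \Q\bigr)/U, \qquad a \mapsto aP,$$
and choose $P$ so that $\phi_{P}$ has maximal rank over $\Q$. We must show that
$\phi_{P}$ is injective.

For every $P' \in \Gamma \otimes \Q$ we have
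$\phi_{P'}(\ker\phi_{P}) \subseteq \im\phi_{P}$. Indeed, suppose that
$\phi_{P}(a)=0$ and $\phi_{P'}(a) \notin \im\phi_{P}$, and let
$\phi_{P}(a_{1}),\ldots,\phi_{P}(a_{k})$ be a basis of $\im\phi_{P}$. The vectors
$\phi_{P+tP'}(a_{i})$ together with $\phi_{P'}(a)$ are independent for $t=0$,
hence for some rational $t \neq 0$. As $\phi_{P+tP'}(a)=t\phi_{P'}(a)$, this
contradicts maximality.

If the left ideal $\ker\phi_{P}$ is non-zero, it contains a primitive idempotent
$e$. By the preceding paragraph $e(\Gamma \otimes \Q) \subseteq U+DP$, and so
$$e(\Gamma \otimes \Q) \subseteq eDP_{1}+\cdots+eDP_{j}+eDP.$$
The simple module $De$ occurs in the faithful $D$-module $H_{1}(G(\C),\Q)$, so
$\dim eD = \dim De \leq b$. Since $eP \in eU$, the right side has dimension less
than $sb$. The left side has dimension at least $r$, because a multiple of $e$
is a non-zero endomorphism of $G$. This is a contradiction.
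\end{proof}

\subsection{The index of a Galois element}

Let $\cG = \Gal(\Fbar/F)$, with Haar probability measure $\mu$. For $n \geq 1$
put $\Gamma_{n} = \{z \in G(\Fbar) : nz \in \Gamma\}$ and
$F_{n} = F(\Gamma_{n})$. Note that $\Gamma_{n}$ contains $G[n]$. For
$\sigma \in \cG$ define
$$\iota_{n}(\sigma) = \bigl[G[n] : (\sigma-1)\Gamma_{n}\bigr], \qquad
\iota(\sigma) = \sup_{n}\iota_{n}(\sigma).$$
Each $\iota_{n}$ is a class function on the finite group $\Gal(F_{n}/F)$. The
\emph{predicted density} of the introduction is
$\delta(m) = \mu\{\sigma : \iota(\sigma)=m\}$. This definition is explained by
the following standard lemma.

\begin{lemma} \label{l:frob}
If $v \nmid n$ is good, then $F_{n}/F$ is unramified at $v$ and
$\iota_{n}(\Frob_{v}) = \#(Q_{v}/nQ_{v})$.
\end{lemma}
\begin{proof}
Multiplication by $n$ is finite \'etale on the model of $G$ at $v$, which gives
the first assertion. Choose a place of $F_{n}$ above $v$, with Frobenius
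$\sigma$, and identify $G[n]$ with $G(\bar{k}_{v})[n]$ by reduction. The Kummer
map
$$G(k_{v})/nG(k_{v}) \to G[n]/(\sigma-1)G[n], \qquad nz \mapsto \sigma z-z,$$
is injective. Both groups have order $\#G(k_{v})[n]$, so it is bijective. It
carries the image of $\Gamma$ onto the image of $(\sigma-1)\Gamma_{n}$.
\end{proof}

By this lemma and the Chebotarev theorem, for any $\sigma$ and $n$ there is a
finite abelian group $Q$, killed by $n$, with $\iota_{d}(\sigma)=\#(Q/dQ)$ for
all $d \mid n$. In particular $\iota_{n}(\sigma)$ is multiplicative in $n$ and
non-decreasing under divisibility. Also $\iota(\sigma)=1$ if and only if
$\iota_{\ell}(\sigma)=1$ for all primes $\ell$.

\begin{lemma} \label{l:trunc}
Let $y,k$ be positive integers and let $n=\prod_{\ell \leq y}\ell^{k}$.
\begin{enumerate}
\item If $\iota_{\ell^{k}}(\sigma)<\ell^{k}$ for all $\ell \leq y$ and
$\iota_{\ell}(\sigma)=1$ for all $\ell>y$, then
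$\iota(\sigma)=\iota_{n}(\sigma)$.
\item Let $v \nmid n$ be good. If $\iota_{\ell^{k}}(\Frob_{v})<\ell^{k}$ for all
$\ell \leq y$ and $i_{v}$ has no prime factor greater than $y$, then
$i_{v}=\iota_{n}(\Frob_{v})$.
\end{enumerate}
\end{lemma}
\begin{proof}
If a finite abelian group $Q$ satisfies $\#(Q/\ell^{k}Q)<\ell^{k}$, then
$\ell^{k}$ kills its $\ell$-part. Applied to $Q_{v}$, this gives (2). Applied to
the group attached to $\sigma$ and a multiple $n'$ of $n$, it gives
$\iota_{n'}(\sigma)=\iota_{n}(\sigma)$, whence (1).
\end{proof}

\subsection{The predicted distribution} \label{s:pred}

In this subsection we put $s=b+1$ and assume that $r \geq sb$. Fix
$P_{1},\ldots,P_{s}$ as in Lemma~\ref{l:indep}. Given $n$, choose $z_{i}$ with
$nz_{i}=P_{i}$ and set
$$t_{n}(\sigma) = (\sigma z_{i}-z_{i})_{i} \in G[n]^{s}.$$
The coordinates of $t_{n}(\sigma)$ lie in $(\sigma-1)\Gamma_{n}$. If $\tau$ fixes
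$G[n]$ pointwise, then $t_{n}(\tau)$ does not depend on the $z_{i}$ and
\begin{equation} \label{eq:cocycle}
t_{n}(\tau\sigma) = t_{n}(\tau)+t_{n}(\sigma).
\end{equation}
We use the following form of the theorem of Ribet \cite{Ribet} and Bertrand
\cite[Theorem 1]{Bertrand}. It applies because $G^{s}$ is the product of an
abelian variety and a torus and $(P_{1},\ldots,P_{s})$ generates a dense
subgroup of it.

\begin{proposition} \label{p:ribet}
There is a constant $c$, depending only on $F$, $G$ and the $P_{i}$, such that
for all $n$ the group $W_{n}=t_{n}\bigl(\Gal(\Fbar/F(G[n]))\bigr)$ has index at
most $c$ in $G[n]^{s}$.
\end{proposition}

\begin{lemma} \label{l:tail}
For every prime $\ell$ and every $k \geq 1$,
$$\mu\{\iota_{\ell}>1\} \leq 2c\,\ell^{-2}, \qquad
\mu\{\iota_{\ell^{k}} \geq \ell^{k}\} \leq c\,\ell^{-k/b}.$$
\end{lemma}
\begin{proof}
By (\ref{eq:cocycle}), on each coset of $\Gal(\Fbar/F(G[n]))$ the function
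$t_{n}$ is uniformly distributed over a coset of $W_{n}$. Hence
$\mu\{t_{n} \in Z\} \leq c\,\#Z/n^{bs}$ for any $Z \subseteq G[n]^{s}$.

If $\iota_{\ell}(\sigma)>1$, the coordinates of $t_{\ell}(\sigma)$ lie in a
common subgroup of index $\ell$ in $G[\ell]$. There are fewer than $2\ell^{b-1}$
such subgroups, and each accounts for a proportion $\ell^{-s}$ of $G[\ell]^{s}$.
This proves the first bound.

If $\iota_{\ell^{k}}(\sigma) \geq \ell^{k}$, then
$G[\ell^{k}]/(\sigma-1)\Gamma_{\ell^{k}}$, which is generated by $b$ elements,
has a cyclic quotient of order $\ell^{j}$ with $j=\lceil k/b \rceil$. Thus the
coordinates of $t_{\ell^{k}}(\sigma)$ are all killed by one of at most
$\ell^{jb}$ surjections $G[\ell^{k}] \to \Z/\ell^{j}$. This event has measure at
most $c\,\ell^{jb-js}=c\,\ell^{-j}$.
\end{proof}

With $y,k,n$ as in Lemma~\ref{l:trunc}, we conclude that
\begin{equation} \label{eq:eps}
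\mu\{\iota \neq \iota_{n}\} \leq \eps(y,k) :=
\frac{2c}{y}+c\sum_{\ell \leq y}\ell^{-k/b}.
\end{equation}
The right side tends to zero if first $k$ and then $y$ tends to infinity. So
$\iota$ is finite almost everywhere; that is, $\sum_{m}\delta(m)=1$.

We next show that positivity is decided at a finite level. For the application
to inert primes we allow an extra Frobenius condition. Fix a finite Galois
extension $E/F$, and let $C \subseteq \cG$ be the inverse image of a union of
conjugacy classes in $\Gal(E/F)$. Put
$$\delta_{C}(m) = \mu\{\sigma \in C : \iota(\sigma)=m\}, \qquad
N = \prod_{\ell \leq c[E:F]}\ell.$$

\begin{proposition} \label{p:pos}
One has $\delta_{C}(1)>0$ if and only if there is a good place $v \nmid N$,
unramified in $E$, such that $\Frob_{v} \in C$ and $i_{v}$ is prime to $N$.
\end{proposition}
\begin{proof}
Let $C' = \{\sigma \in C : \iota_{N}(\sigma)=1\}$. By Lemma~\ref{l:frob} and the
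Chebotarev theorem, a place as in the statement exists if and only if
$\mu(C')>0$. Clearly $\delta_{C}(1) \leq \mu(C')$.

Let $n$ be squarefree and prime to $N$, and let $\cH$ be the group of elements
of $\cG$ fixing $E$, $\Gamma_{N}$ and $G[n]$ pointwise. We claim that
$t_{n}(\cH)=G[n]^{s}$. On the group of $\tau$ fixing $E$ and $G[Nn]$, the image
of $t_{Nn}$ has index at most $c[E:F]$. The same therefore holds for the image
of $t_{n}=Nt_{Nn}$ in $G[n]^{s}$. Every prime factor of $n$ exceeds $c[E:F]$, so
the latter image is all of $G[n]^{s}$. For such $\tau$ we have
$\tau^{N} \in \cH$ and $t_{n}(\tau^{N})=Nt_{n}(\tau)$. As $N$ is invertible
modulo $n$, the claim follows.

The set $C'$ is a union of cosets of $\cH$, and on each of them $t_{n}$ is
uniformly distributed over $G[n]^{s}=\prod_{\ell \mid n}G[\ell]^{s}$. We have
$\iota_{n}(\sigma)=1$ whenever the coordinates of $t_{n}(\sigma)$ generate
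$G[n]$. Counting subgroups of index $\ell$ as before gives
$$\mu\{\sigma \in C' : \iota_{n}(\sigma)=1\} \geq
\mu(C')\prod_{\ell \mid n}(1-2\ell^{-2}).$$
Letting $n$ exhaust the primes not dividing $N$, we obtain
$\delta_{C}(1) \geq \mu(C')\prod_{\ell}(1-2\ell^{-2})$. The product is positive.
\end{proof}

\section{Interpolation determinants} \label{s:det}

\subsection{A non-zero determinant}

In this section we assume only that $r \geq 1$. Embed $A$ in a projective space
and $T$ as a closed subvariety of an affine space. The Segre map then gives a
locally closed immersion $G \subseteq \PP^{M}$ over $F$. Let $h$ be the absolute
logarithmic height on $\PP^{M}$, and fix generators
$\gamma_{1},\ldots,\gamma_{u}$ of $\Gamma$. For $B \geq 1$ and integers
$|n_{i}| \leq B$ we have
\begin{equation} \label{eq:height}
h(n_{1}\gamma_{1}+\cdots+n_{u}\gamma_{u}) \ll B^{\kappa}.
\end{equation}
On $A$ this follows by comparison with a N\'eron--Tate height. On $T$ the
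coordinates are linear combinations of characters over $\Fbar$, so their heights
are $O(B)$.

We need the zero estimate of Philippon \cite[Th\'eor\`eme 2.1]{Philippon} in the
case without multiplicities, which goes back to Masser and W\"ustholz \cite{MW}.
For a finite set $\Sigma \subseteq G(\C)$ containing $0$, write $\Sigma(g)$ for
the set of sums of $g$ elements of $\Sigma$.

\begin{proposition} \label{p:zero}
There is a constant $c_{1} \geq 1$, depending only on $G \subseteq \PP^{M}$, with
the following property. If a form of degree $L \geq 1$ vanishes on $\Sigma(g)$
but not on all of $G$, then there is a proper algebraic subgroup $H$ of $G_{\C}$
such that the image of $\Sigma$ in $G/H$ has at most $c_{1}L^{g}$ elements.
\end{proposition}

For $L \geq 1$, choose monomials $f_{1},\ldots,f_{R}$ of degree $L$ which give a
basis of the forms of degree $L$ modulo those vanishing on $G$. Since $G$ has
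dimension $g$,
\begin{equation} \label{eq:hilb}
L^{g}/g! \leq \binom{L+g}{g} \leq R \leq (L+1)^{M}.
\end{equation}

\begin{lemma} \label{l:det}
There are points $x_{1},\ldots,x_{R} \in \Gamma$ with
$h(x_{i}) \ll L^{\kappa g/r}$ such that
$\det\bigl(f_{j}(\mathbf{x}_{i})\bigr) \neq 0$, where
$\mathbf{x}_{i} \in F^{M+1}$ is a vector of homogeneous coordinates for $x_{i}$.
\end{lemma}
\begin{proof}
Let $B$ be the least positive integer with $B^{r}>c_{1}L^{g}$, and let
$$\Sigma = \{n_{1}\gamma_{1}+\cdots+n_{u}\gamma_{u} : 0 \leq n_{i}<B\}.$$
For any proper algebraic subgroup $H$, Lemma~\ref{l:quot} shows that some $r$ of
the $\gamma_{i}$ are independent modulo $H$. The image of $\Sigma$ in $G/H$ thus
has at least $B^{r}$ elements. By Proposition~\ref{p:zero}, no non-trivial linear
combination of the $f_{j}$ vanishes on $\Sigma(g)$. So the matrix of values of
the $f_{j}$ on $\Sigma(g)$ has rank $R$, and we take points giving $R$
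independent rows. Their heights are bounded by (\ref{eq:height}), as
$B \ll L^{g/r}$.
\end{proof}

\subsection{Places of small reduction}

Set
$$\alpha = \frac{1}{g}+\frac{\kappa}{r}, \qquad
\eta = g-\frac{1}{\alpha} = \frac{\kappa g^{2}}{r+\kappa g}.$$
The next two results contain Theorem~B.

\begin{theorem} \label{t:small}
For $X \geq 1$, let $V(X)$ be the set of good places with
$\#\red_{v}\Gamma \leq X$. Then
$$\sum_{v \in V(X)}\log\Nv \ll X^{\alpha}.$$
\end{theorem}
\begin{proof}
The immersion $G \subseteq \PP^{M}$ extends to the integral model of $G$ at all
but finitely many places. The exceptions contribute $O(1)$ to the sum, and we
remove them from $V(X)$.

Take $L = \lceil (2\,g!\,X)^{1/g} \rceil$, so that $R \geq 2X$ by
(\ref{eq:hilb}). Let $\Delta \in F^{\times}$ be the determinant of
Lemma~\ref{l:det}. Normalize the absolute values of $F$ so that the product
formula holds and a uniformizer at a finite place $v$ has absolute value
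$\Nv^{-1}$. With $\|\cdot\|_{v}$ the maximum norm, put
$$\Delta_{v} = |\Delta|_{v}\prod_{i=1}^{R}\|\mathbf{x}_{i}\|_{v}^{-L}.$$
This number is unchanged when the $\mathbf{x}_{i}$ are rescaled. Expanding the
determinant, we see that $\Delta_{v} \leq 1$ at finite places, and that the
product of the $\Delta_{v}$ over the infinite places is at most $(R!)^{[F:\Q]}$.

Let $v \in V(X)$, and rescale so that $\|\mathbf{x}_{i}\|_{v}=1$ for all $i$.
Points with the same reduction in $G(k_{v})$ give proportional rows of the matrix
$(f_{j}(\mathbf{x}_{i}))$ modulo $v$. The reduced matrix therefore has rank at
most $X \leq R/2$. Hence at least $R/2$ of its elementary divisors over the
valuation ring are non-units, and $\Delta_{v} \leq \Nv^{-R/2}$.

The product formula gives
$\sum_{v}\log\Delta_{v} = -[F:\Q]\,L\sum_{i}h(x_{i})$. It follows that
$$\frac{R}{2}\sum_{v \in V(X)}\log\Nv \leq
[F:\Q]\Bigl(R\log R+L\sum_{i=1}^{R}h(x_{i})\Bigr) \ll R\,L^{1+\kappa g/r}.$$
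As $L \ll X^{1/g}$, the theorem follows on dividing by $R$.
\end{proof}

\begin{corollary} \label{c:large}
Let $\beta>\eta$. The number of good $v$ with $\Nv \leq x$ and
$i_{v}>x^{\beta}$ is $o(x/\log x)$. Consequently $i_{v} \leq \Nv^{\beta}$ outside
a set of density zero.
\end{corollary}
\begin{proof}
We have $\#G(k_{v}) \leq (4\Nv)^{g}$. The places in question thus lie in $V(X)$
with $X=\max(1,4^{g}x^{g-\beta})$. Their number is $O(X^{\alpha})$, and
$\alpha(g-\beta)<1$. This proves the first assertion.

For the second, choose $\beta'$ with $\eta<\beta'<\beta$. For large $x$, a place
with $\Nv>x/(\log x)^{2}$ and $i_{v}>\Nv^{\beta}$ has $i_{v}>x^{\beta'}$. There
are only $o(x/\log x)$ places of smaller norm, so we conclude by the first
assertion for $\beta'$.
\end{proof}

\section{The distribution of the index}

Throughout this section we assume GRH, together with
\begin{equation} \label{eq:rank}
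r > \kappa g\,(2gb-1).
\end{equation}
For an abelian variety this reads $r>8g^{3}-2g$, and for a torus
$r>2g^{3}-g$. It is equivalent to $b\eta<1/2$. Since $\kappa g \geq b$, it also
implies
$$r \geq 2b^{2}-b+1 \geq b(b+1).$$
So the results and notation of Section~\ref{s:pred} are available, with $s=b+1$.

\subsection{Prime divisors of the index} \label{s:middle}

Let $K$ be a number field of degree $n_{K}$ and discriminant $d_{K}$, and let
$\pi_{K}(x)$ count its prime ideals of norm at most $x$. Under GRH one has, for
$x \geq 2$ and with an absolute implied constant,
\begin{equation} \label{eq:grh}
\pi_{K}(x) \ll \frac{x}{\log x}+\sqrt{x}\,\bigl(\log|d_{K}|+n_{K}\log x\bigr);
\end{equation}
see \cite{LO} or \cite[Th\'eor\`eme 4]{Serre}. This is our only use of GRH. We
also need the consequence
\begin{equation} \label{eq:disc}
\log|d_{K}| \leq n_{K}\sum_{p \mid d_{K}}(\log p+\log n_{K})
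\end{equation}
of Hensel's bound for the different \cite[Section 1]{Serre}.

\begin{lemma} \label{l:middle}
For every prime $\ell$ and every $x \geq 2$,
$$\#\{v \text{ good} : \Nv \leq x,\ \ell \mid i_{v}\} \ll
\frac{x}{\ell^{2}\log x}+\ell^{b-1}\sqrt{x}\,\log(\ell x).$$
\end{lemma}
\begin{proof}
Let $\Omega$ be the set of tuples $(H,z_{1}+H,\ldots,z_{s}+H)$, where $H$ is a
subgroup of index $\ell$ in $G[\ell]$ and $\ell z_{i}=P_{i}$. The group $\cG$
acts on $\Omega$ through $\Gal(F_{\ell}/F)$. There are fewer than $2\ell^{b-1}$
subgroups $H$, and the tuples with given $H$ form a torsor under
$(G[\ell]/H)^{s}$. The group $W_{\ell}$ has at most $c$ orbits on this torsor.
Hence $\#\Omega \leq 2\ell^{b-1+s}$, and $\cG$ has at most $2c\,\ell^{b-1}$
orbits on $\Omega$.

Each orbit corresponds to a subextension $K$ of $F_{\ell}/F$, and
$\sum_{K}[K:F]=\#\Omega$. These fields are unramified over $\Q$ outside $\ell$
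and a fixed finite set of primes. So (\ref{eq:disc}) gives
$\log|d_{K}| \ll [K:F]\log\ell$, and (\ref{eq:grh}) gives
\begin{equation} \label{eq:sum}
\sum_{K}\pi_{K}(x) \ll
\ell^{b-1}\frac{x}{\log x}+\ell^{b-1+s}\sqrt{x}\,\log(\ell x).
\end{equation}

Now let $v \nmid \ell$ be good with $\ell \mid i_{v}$, and let $\sigma$ be a
Frobenius element at $v$. By Lemma~\ref{l:frob}, $(\sigma-1)\Gamma_{\ell}$ lies
in some subgroup $H$ of index $\ell$. Then $\sigma H=H$, and $\sigma$ fixes all
$\ell^{s}$ tuples with first entry $H$. The fixed points of $\sigma$ on $\Omega$
correspond to the primes of degree one over $v$ in the fields $K$. So if
$\Nv \leq x$, then $v$ contributes at least $\ell^{s}$ to the left side of
(\ref{eq:sum}). We divide by $\ell^{s}$ and allow for the at most $[F:\Q]$ places
above $\ell$.
\end{proof}

\begin{proposition} \label{p:tail}
For $y \geq 1$, the good places $v$ for which $i_{v}$ has a prime factor greater
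than $y$ have upper density $O(1/y)$.
\end{proposition}
\begin{proof}
Choose $\beta$ with $\eta<\beta<1/(2b)$. By Corollary~\ref{c:large}, only
$o(x/\log x)$ places of norm at most $x$ have a prime factor of $i_{v}$ exceeding
$x^{\beta}$. Summing Lemma~\ref{l:middle} over $y<\ell \leq x^{\beta}$ bounds the
number of the remaining ones by
$$O\Bigl(\frac{x}{y\log x}+x^{1/2+b\beta}\log x\Bigr).$$
The second term is $o(x/\log x)$.
\end{proof}

\subsection{The density theorem} \label{s:main}

Let $E$, $C$ and $N$ be as in Section~\ref{s:pred}. Theorem~A is the case
$G=A$, $E=F$, $C=\cG$ of the following result.

\begin{theorem} \label{t:main}
Assume GRH. Let $G$ be the product of an abelian variety and a torus over $F$,
and let $\Gamma \subseteq G(F)$ be a finitely generated subgroup satisfying
\textup{(\ref{eq:rank})}. For each $m \geq 1$, the set of good places $v$ with
$\Frob_{v} \in C$ and $i_{v}=m$ has density $\delta_{C}(m)$, and
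$\sum_{m}\delta_{C}(m)=\mu(C)$. The density $\delta_{C}(1)$ is positive if and
only if some good $v \nmid N$, unramified in $E$, has $\Frob_{v} \in C$ and
$i_{v}$ prime to $N$.
\end{theorem}
\begin{proof}
Fix $y$ and $k$, and put $n=\prod_{\ell \leq y}\ell^{k}$. By Lemma~\ref{l:tail}
and the Chebotarev theorem, the places with
$\iota_{\ell^{k}}(\Frob_{v}) \geq \ell^{k}$ for some $\ell \leq y$ have density
at most $\eps(y,k)$. Together with Proposition~\ref{p:tail} and
Lemma~\ref{l:trunc}(2), this shows that $i_{v}=\iota_{n}(\Frob_{v})$ outside a
set of upper density $O(\eps(y,k))$.

The Chebotarev theorem for $EF_{n}/F$ shows that the places with
$\Frob_{v} \in C$ and $\iota_{n}(\Frob_{v})=m$ have density
$\mu\{\sigma \in C : \iota_{n}(\sigma)=m\}$. By (\ref{eq:eps}) this is within
$\eps(y,k)$ of $\delta_{C}(m)$. So the upper and lower densities of the set in
the theorem are both $\delta_{C}(m)+O(\eps(y,k))$. Letting first $k$ and then $y$
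tend to infinity proves the first assertion. The formula for the sum holds
because $\iota$ is finite almost everywhere. The last assertion is
Proposition~\ref{p:pos}.
\end{proof}

\subsection{Examples of positive density} \label{s:ex}

The constant $c$ depends on $\Gamma$ only through the points $P_{i}$. We may
therefore enlarge $\Gamma$ without changing $N$.

\begin{corollary}
Assume GRH, and let $K$ be a cyclic extension of $\Q$. There is a finitely
generated subgroup of $K^{\times}$ which surjects onto
$(\cO_{K}/p)^{\times}$ for a set of inert primes $p$ of positive density.
\end{corollary}
\begin{proof}
Take $F=\Q$, $G=\Res_{K/\Q}\Gm$ and $E=K$, and let $C$ correspond to the
generators of $\Gal(K/\Q)$. Here $g=[K:\Q]$. Choose $2g^{3}$ distinct primes
$p_{j}$ which split completely in $K$, and for each a generator $a_{j}$ of a
positive power of one prime above $p_{j}$. A non-trivial character of $G$ takes
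$a_{j}$ to a number which is a unit away from $p_{j}$ and has non-zero valuation
at some prime above $p_{j}$. Hence the group $\Gamma_{0}$ generated by the
$a_{j}$ has $r(\Gamma_{0})=2g^{3}$.

Choose the $P_{i}$ in $\Gamma_{0}$, and let $p_{0} \nmid N$ be a good inert
prime. Adjoin to $\Gamma_{0}$ an element of $\cO_{K}$ generating
$(\cO_{K}/p_{0})^{\times}$. The resulting group is primitive at $p_{0}$, and
Theorem~\ref{t:main} applies.
\end{proof}

\begin{corollary}
Assume GRH, and let $A$ be an abelian variety over $F$ of dimension $g \geq 1$.
There is a finite extension $F'/F$ such that $A(F') \to A(k_{w})$ is surjective
for a set of places $w$ of $F'$ of positive density.
\end{corollary}
\begin{proof}
Write $A_{\Fbar}$ as a sum of simple abelian subvarieties. Each has infinite rank
over $\Fbar$ \cite{FJ}. Choose a finitely generated subgroup of rank $8g^{3}$ in
each, and enlarge $F$ so that their sum $\Gamma_{0}$ lies in $A(F)$. A non-zero
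endomorphism of $A_{\Fbar}$ has finite kernel on one of these subvarieties. So
$\Gamma_{0}$ satisfies (\ref{eq:rank}) over every finite extension of $F$. Fix
the $P_{i}$ in $\Gamma_{0}$, with constant $c$.

Let $\pi : A \to \PP^{g}$ be a finite morphism over $F$, of degree $e$, and let
$v$ be a good place of residue characteristic greater than $ce^{2g}$. Each fibre
of $A(F_{v}) \to A(k_{v})$ is open and non-empty, so it contains a point at which
$\pi$ is \'etale. Its image therefore contains a non-empty open subset of
$\PP^{g}(F_{v})$, and hence a point of $\PP^{g}(F)$. Thus every element of
$A(k_{v})$ lifts to a point of $A(F_{v})$ which is algebraic of degree at most
$e$ over $F$.

The group $A(k_{v})$ is generated by $2g$ elements. Lifting them gives a field
$F' \subseteq F_{v}$ with $[F':F] \leq e^{2g}$ such that $A(F')$ is primitive at
the induced place $w$. Over $F'$, Proposition~\ref{p:ribet} holds for the same
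$P_{i}$ with the constant $ce^{2g}$, so $w$ does not divide the corresponding
$N$. Now apply Theorem~\ref{t:main} to $\Gamma=A(F')$.
\end{proof}

\end{document}
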